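# Fault-Tolerant Distance Labels and Oracles with Optimal O(k) Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fault-tolerant distance labeling scheme estimates the distance between $s$ and $t$ after a set $F$ of at most $f$ failures, using only the labels of $s$, $t$ and $F$. For labels of roughly $\mathrm{poly}(f)\,n^{1/k}$ bits built in polynomial time, the best known stretch independent of $f$ was $O(k^4)$ for edge failures and $O(k^6)$ for vertex failures. We obtain stretch $O(k)$ in both models. This is optimal up to a constant factor, even without failures. Our labels have $\tilde O(fn^{1/k})$ bits for edge failures and $\tilde O(f^5n^{1/k})$ bits for vertex failures. We also obtain distance sensitivity oracles of stretch $O(k)$, with space $\tilde O(fn^{1+1/k})$ and $\tilde O(f^2n^{1+1/k})$ respectively. The main tool is a version, for a set of terminals, of the proper low-diameter router decomposition of Chuzhoy and Parter.

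## 1. Introduction

Let $G$ be a simple undirected $n$-vertex graph with positive integer edge lengths bounded by $\mathrm{poly}(n)$. A *query* consists of two vertices $s,t$ and a set $F$ of at most $f$ failed edges or vertices, with $s,t\notin F$. An answer $\hat d$ has *stretch* $\beta$ if
$$\mathrm{dist}_{G-F}(s,t)\le \hat d\le \beta\cdot \mathrm{dist}_{G-F}(s,t).$$
A *labeling scheme* answers from the labels of $s$, $t$ and the elements of $F$ alone. An *oracle* is a centralized data structure for the same queries. The notation $\tilde O$ hides $\mathrm{polylog}(n)$ factors. "With high probability" means with probability at least $1-n^{-c}$, for any prescribed constant $c$.

Without failures, Thorup and Zwick [TZ] achieve stretch $2k-1$ with $\tilde O(n^{1/k})$-bit labels. Their girth argument shows unconditionally that stretch $\beta$ requires labels of $n^{\Omega(1/\beta)}$ bits and oracles of $n^{1+\Omega(1/\beta)}$ bits.

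Dory and Parter [DP] asked for fault-tolerant labels and oracles whose stretch is independent of $f$. Such schemes were found in 2026 by Haeupler, Long, Roeyskoe and Saranurak [HLRS] for edge failures, and by Long [Lo] for vertex failures. Both lose a polynomial in $k$, and Long names tradeoffs analogous to Thorup and Zwick's as the ideal. We show that stretch linear in $k$ is achievable with $\mathrm{poly}(f)$ overhead in size.

### 1.1 Results

**Theorem 1 (labels).** For all integers $f,k\ge1$ there are labeling schemes of stretch $O(k)$, constructed in randomized polynomial time, with the following sizes.

* (a) For $f$ edge failures, vertex labels have $\tilde O(n^{1/k})$ bits and edge labels have $\tilde O(fn^{1/k})$ bits. Decoding takes $\tilde O(f^2n^{1/k})$ time.
* (b) For $f$ vertex failures, labels have $\tilde O(f^5n^{1/k})$ bits. Decoding takes $\tilde O(f^6n^{1/k})$ time.

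The answer is never below the true distance. For each fixed query, the upper bound holds with high probability.

**Theorem 2 (oracles).** With the same stretch, query times and guarantees, there are oracles of size $\tilde O(fn^{1+1/k})$ for edge failures and $\tilde O(f^2n^{1+1/k})$ for vertex failures.

**Corollary 3 (all queries).** At the cost of one more factor $O(f)$ in size and query time, with high probability these structures answer all queries simultaneously with stretch $O(k)$.

The table compares labeling schemes.

| Failures | Source | Stretch | Label size | Guarantee |
|---|---|---|---|---|
| edge | [DP] | $O(kf)$ | $\tilde O(n^{1/k})$ | each query |
| edge | [HLRS] | $O(k^4)$, or $O(k^3)$ with exponential preprocessing | $\tilde O(f^4n^{1/k})$ | deterministic |
| edge | **this paper** | $O(k)$ | $\tilde O(fn^{1/k})$ | each query |
| edge | **this paper** | $O(k)$ | $\tilde O(f^2n^{1/k})$ | all queries |
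| vertex | [Lo] | $O(k^6)$ | $f^3n^{1/k}\log^{O(k)}n$ | each query |
| vertex | **this paper** | $O(k)$ | $\tilde O(f^5n^{1/k})$ | each query |

Taking $k=\lceil\log_2 n\rceil$ gives stretch $O(\log n)$ under vertex failures with $\mathrm{poly}(f,\log n)$-bit labels. To our knowledge, labels of this size were not known for any polylogarithmic stretch. The size bound in [Lo] is superpolylogarithmic for every $k$.

The previous oracles in this regime are the following.

* For edge failures, [CLPR] has stretch $O(kf)$ and space $\tilde O(fn^{1+1/k})$, and [HLRS] has stretch $O(k^4)$ and space $\tilde O(f^4n^{1+1/k})$.
* For vertex failures, [Lo] has stretch $O(k^6)$ and space $\tilde O(f^2n^{1+1/k})$.

For edge failures and polylogarithmic stretch, the smaller space bound $\sqrt f\,n^{1+o(1)}$ is also known [PT].

**What is not improved.** Our stretch is a large constant times $k$, not $2k-1$. Our construction is randomized, whereas that of [HLRS] is deterministic. For vertex failures, our label size and query time have a higher power of $f$ than Long's. His oracle processes $F$ in $\tilde O(f^5n^{1/k})$ time and then answers each pair in $\tilde O(f)$ time.

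### 1.2 Approach and credits

Chuzhoy and Parter [CP] maintain dynamic spanners by decomposing a graph into low-diameter clusters of small overlap that are *proper* routers. This means that the short, low-congestion routes of a cluster stay inside it. A small leftover is passed to the next level. We adapt this idea, without using their theorems as black boxes.

Properness matters for the following reason. The schemes of [HLRS, Lo] pay one factor $k$ to place a path in a cluster, and at least one more to route between vertices of that cluster. In Section 3, a single tree of depth $O(k)$ times the distance scale both defines a cluster and routes its terminals.

We also avoid paying for the number of levels. The label of each failure names a few *guards*. We cut the true shortest path at the guards and handle each segment at a single level. Flow–cut duality gives the required dichotomy (Section 4). A region with a large short flow to the terminals can reach the root of its cluster despite the failures. A region with a small such flow has a small cut, from which we sample guards. We choose regions whose flow is near the threshold, so that both statements hold.

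We use several other known ideas:

* sparse covers [AP];
* multiplicative weights over trees [Rä], in a metric mixing length and congestion [GHZ];
* terminal hierarchies, Euler-tour intervals, rounding of fractional cuts, and copying short vertex labels into the labels of failures [LPS, HLRS, Lo];
* keeping $f+1$ neighbors [DuP];
* random vertex subsets that avoid all failures [DK], with a related coloring idea in [PPP].

## 2. Setting

In Sections 2–5, $H$ is a graph on $N\ge2$ vertices with positive edge lengths $\ell$. Its vertices are partitioned into a *reliable* set $R$ and a *fallible* set $X$. A *failure set* is a set $F\subseteq X$ with $|F|\le f$. A vertex set is *intact* if it is disjoint from $F$.

In the *subdivided case*, $H$ is obtained by subdividing every edge of some graph once, and $X$ is the set of subdivision vertices. This case models edge failures.

Fix a scale $h>0$ and an integer $\kappa\ge1$. A path is *short* if its length is at most $h$. Paths are simple and may consist of one vertex. For a function $w$ on vertices, $w(P)$ is its sum over the vertices of $P$. Functions on $X$ are extended by zero to $R$. Set
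$$\alpha=\lceil N^{1/\kappa}\ln N\rceil+1,\qquad D=4\kappa h,\qquad L=\lfloor\log_2N\rfloor+1,$$
$$\gamma=\lceil\ln(10L)\rceil,\qquad \lambda=1+18\gamma\kappa\alpha,\qquad \tau=f+10Lf\lambda .$$

The *depth* of a rooted tree is the maximum length of a path to its root. We include a proof of the following standard cover lemma [AP].

**Lemma 4.** Given a graph on at most $N$ vertices with positive edge lengths, and $r>0$, one can compute in polynomial time a family of rooted subtrees such that:

* every tree has depth at most $(2\kappa-1)r$;
* every vertex lies in at most $\alpha$ trees;
* every ball of radius $r$ is contained in the vertex set of one tree.

*Proof.* Let $Y$ initially contain all vertices, and run phases until $Y$ is empty. A phase starts with $Z=Y$ and with $J$ equal to the whole graph. While $Z\neq\emptyset$, pick $x\in Z$ and the least $j\ge0$ with
$$|Z\cap B_J(x,(2j+2)r)|\le N^{1/\kappa}\,|Z\cap B_J(x,2jr)|,$$
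where $B_J$ denotes a ball in $J$. Since $|Z|\le N$, we have $j\le\kappa-1$. Output a shortest-path tree of $B_J(x,(2j+1)r)$ rooted at $x$. Then remove $Z\cap B_J(x,2jr)$ from $Y$, remove $B_J(x,(2j+2)r)$ from $Z$, and remove the vertices of the tree from $J$.

By the triangle inequality, the original $r$-ball of every vertex still in $Z$ remains inside $J$. So the tree contains the $r$-ball of every vertex removed from $Y$. The trees of one phase are disjoint. Each phase removes at least an $N^{-1/\kappa}$ fraction of $Y$, so there are at most $\alpha$ phases. ∎

## 3. Proper routers for a set of terminals

Let $A\subseteq X$ be a set of *terminals*. For a rooted subtree $T$ of $H$, let $\mathrm{load}_T(z)$ be the number of terminals that are proper descendants of $z$ in $T$. It is $0$ if $z\notin V(T)$.

**Lemma 5.** For every nonempty $A\subseteq X$, one can sample in polynomial time a family $\mathcal T$ of rooted subtrees of $H$ and a set $A'\subseteq X$ with the following properties.

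* (a) Always, every tree has depth at most $D$, every vertex lies in at most $\alpha$ trees, and $|A'|\le|A|/2$.
* (b) For every $z\in X$, $\ \mathbb E\sum_{T\in\mathcal T}\mathrm{load}_T(z)\le\lambda$.
* (c) For every short path $P$, with probability at least $1-1/(10L)$, either $P$ meets $A'$ or $V(P)\subseteq V(T)$ for some $T\in\mathcal T$.

*Proof.* Let $M=|A|/(3\gamma)$.

*A cover for given penalties.* Let $w:X\to\mathbb R_{\ge0}$ satisfy $w(X)=M$. Delete the vertices with $w>1$, and give each remaining edge the length
$$\ell_w(xy)=\frac{\ell(xy)}h+\frac{w(x)+w(y)}2 .$$
Let $\mathcal T(w)$ be the family given by Lemma 4 for these lengths, with $r=2$.

A short path with $w(P)\le1$ has no deleted vertex and has $\ell_w(P)\le2$. Its vertices therefore lie in one tree of $\mathcal T(w)$.

A tree path to a root has $\ell_w$-length at most $4\kappa-2$. Hence its $\ell$-length is at most $D$. Its $w$-weight is at most $4\kappa$, since each endpoint has weight at most $1$. Write $\Lambda_w(z)=\sum_{T\in\mathcal T(w)}\mathrm{load}_T(z)$. Summing over the at most $\alpha|A|$ paths from terminals to roots gives
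$$\sum_{z\in X}w(z)\Lambda_w(z)\le4\kappa\alpha|A|=12\gamma\kappa\alpha M. \tag{1}$$

*Multiplicative weights.* Let $B=\alpha N$, so that $0\le\Lambda_w\le B$. Let $I=\lceil B\log_2N\rceil$ and $p_1\equiv1$ on $X$. For $j=1,\dots,I$, put
$$w_j=\frac{M\,p_j}{p_j(X)},\qquad p_{j+1}(z)=p_j(z)\Big(1+\frac{\Lambda_{w_j}(z)}B\Big).$$
By (1), $p_{j+1}(X)\le p_j(X)\,e^{12\gamma\kappa\alpha/B}$. Since $1+x\ge2^x$ on $[0,1]$, every $z\in X$ satisfies
$$2^{\sum_j\Lambda_{w_j}(z)/B}\le p_{I+1}(z)\le N e^{12\gamma\kappa\alpha I/B}.$$
Taking logarithms gives
$$\frac1I\sum_{j=1}^I\Lambda_{w_j}(z)\le1+\frac{12\gamma\kappa\alpha}{\ln2}\le\lambda .$$

*Sampling.* Choose $j\in\{1,\dots,I\}$ uniformly and let $\mathcal T=\mathcal T(w_j)$. Let $A'$ consist of $\lfloor|A|/2\rfloor$ independent draws from the distribution $w_j/M$. Properties (a) and (b) follow.

For (c), condition on $j$. If $w_j(P)\le1$, then the vertices of $P$ lie in one tree. Otherwise $M>1$, so $|A|\ge2$ and $\lfloor|A|/2\rfloor\ge|A|/3=\gamma M$. Each draw hits $P$ with probability more than $1/M$. So all draws miss $P$ with probability at most $e^{-\gamma}\le1/(10L)$. ∎

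## 4. Inside one cluster

Fix $A\subseteq X$ and a rooted subtree $T$ of depth at most $D$. Let $S=V(T)$.

### 4.1 Flows and guards

For $Q\subseteq S$, let $\mathcal P(Q)$ be the set of paths in $H[S]$ of length less than $2h$ from a vertex of $Q$ to a vertex of $A$. Define
$$\mathrm{val}(Q)=\max\Big\{\sum_{P\in\mathcal P(Q)}x_P\Big(1-\frac{\ell(P)}{2h}\Big)\ :\ x\ge0,\ \ \sum_{P\ni z}x_P\le1\ \text{ for all }z\in X\Big\}.$$
This is finite because every path in $\mathcal P(Q)$ contains a vertex of $A\subseteq X$. By LP duality,
$$\mathrm{val}(Q)=\min\Big\{y(X)\ :\ y:X\to\mathbb R_{\ge0},\ \ y(P)\ge1-\frac{\ell(P)}{2h}\ \text{ for all }P\in\mathcal P(Q)\Big\}. \tag{2}$$

Separation for (2) is a shortest-path problem with vertex weights $y$ and edge weights $\ell/(2h)$. So the value and an optimal $y$ can be computed in polynomial time. By (2), val is monotone and subadditive, and $\mathrm{val}(\{z\})\le1$ for $z\in X$.

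Call $Q$ *rich* if $\mathrm{val}(Q)\ge\tau$, and *poor* otherwise. A vertex is rich or poor according to its singleton. Since $\tau>1$, **every rich vertex is reliable**. Let $Q^\circ$ be the set of poor vertices of $Q$.

Given a failure set $F$, call $T$ *usable* if
$$f+\sum_{z\in F}\mathrm{load}_T(z)<\tau .$$

**Lemma 6.** If $T$ is usable and $Q\subseteq S$ is rich, then some vertex of $Q$ is within distance $2h+D$ of the root of $T$ in $H-F$.

*Proof.* Let $Z$ consist of $F$ and all terminals that are proper descendants in $T$ of a vertex of $F$. Then $Z\subseteq X$ and $|Z|<\tau$. An optimal flow $x$ for $Q$ has $\sum_Px_P\ge\tau$, while the paths meeting $Z$ carry at most $|Z|$ units. So some path of $\mathcal P(Q)$ avoids $Z$. It ends at a terminal whose tree path to the root avoids $F$. Concatenate the two paths. ∎

For $Q\subseteq S$, define a random *guard set* $K(Q)\subseteq X$ as follows. Take an optimal solution $y$ of (2) for $Q^\circ$, and make $\lceil5\,\mathrm{val}(Q^\circ)\rceil$ independent draws from $y/y(X)$. If $\mathrm{val}(Q^\circ)=0$, let $K(Q)=\emptyset$.

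**Lemma 7.** A short path $P$ in $H[S]$ that meets both $Q^\circ$ and $A$ meets $K(Q)$ with probability at least $9/10$.

*Proof.* A short subpath of $P$ belongs to $\mathcal P(Q^\circ)$, so $y(P)\ge1/2$. Each draw hits $P$ with probability at least $1/(2y(X))$. All draws miss with probability at most $e^{-5/2}<1/10$. ∎

### 4.2 Cells

Put $b=0$ in the subdivided case and $b=f+1$ in general.

**Lemma 8.** One can compute in deterministic polynomial time a family of subsets of $S$, called *cells*, each designated a *piece* or a *patch*, with the following properties.

1. Every cell $Q$ satisfies $\mathrm{diam}(H[Q])\le2D$ and $\mathrm{val}(Q^\circ)<3\tau$. Every piece is rich. Every fallible vertex lies in at most $\alpha$ cells.
2. Every $u\in R\cap S$ has at most $\alpha$ *home cells*, each containing $u$. Every patch has a *list* of at most $b$ pieces, each joined to the patch by an edge of length at most $h$.
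3. Given a failure set $F$, call $u\in R\cap S$ *docked* if it has an intact home cell that is a piece or that lists an intact piece. Let $P$ be a short path in $H[S]$ with ends $u,v\in R$. Suppose that every cell $Q$ for which $Q^\circ$ meets $P$ is intact. Then $u$ and $v$ have a common intact home cell, or both are docked.

*Proof.* **General case.** Make every rich vertex a piece by itself, and let $W=S^\circ$.

While some ball $B_{H[W]}(x,D)$ with $x\in W$ is rich, do the following. Order its vertices by distance from $x$ in $H[W]$, make the shortest rich prefix $Q$ a piece, and remove $Q$ from $W$. This prefix contains a shortest path from $x$ to each of its vertices, so its diameter is at most $2D$. It is a poor set plus one poor vertex, so $\mathrm{val}(Q)<2\tau$. The pieces are pairwise disjoint.

When no rich ball remains, apply Lemma 4 to $H[W]$ with $r=h$. The vertex sets of the resulting trees are the patches. Each patch has diameter at most $2D$. It lies in a ball of radius $D$ in $H[W]$, so it is poor.

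A patch lists the pieces joined to it by an edge of length at most $h$, keeping any $f+1$ of them if there are more. The home cells of $u$ are all cells containing $u$. Properties 1 and 2 hold. In this construction *every* vertex lies in at most $\alpha$ cells.

For property 3, note that each cell either is a reliable singleton or satisfies $Q=Q^\circ$. So every cell meeting $P$ is intact.

If $P$ meets no piece, it is a short path of $H[W]$ and lies in a patch. That patch is a common intact home cell.

Otherwise we show that $u$ is docked; the argument for $v$ is symmetric. This is immediate if $u$ lies in a piece. If not, the maximal prefix of $P$ inside $W$ lies in a patch $C$, which is an intact home cell of $u$. The next vertex of $P$ lies in an intact piece, joined to $C$ by an edge of length at most $h$. Either $C$ lists this piece, or $C$ lists $f+1$ disjoint pieces, one of which is intact.

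**Subdivided case.** If $S\cap R=\emptyset$, create no cells. Otherwise let $T^-$ be the minimal subtree of $T$ containing $S\cap R$. It is the subdivision of a tree on $S\cap R$.

Suppose $V(T^-)$ is poor. Make it the only cell: a patch with an empty list, which is the home of every vertex of $S\cap R$. All its vertices are poor, so under the hypothesis of property 3 it is intact. All three properties follow.

Suppose $V(T^-)$ is rich. Write an Euler tour of $T^-$ as a sequence of vertices, starting at a reliable vertex. Each fallible vertex of $T^-$ occurs twice. Cut the sequence greedily into intervals, closing an interval as soon as its vertex set is rich. At least one interval is closed. Append the poor leftover, if any, to the last closed interval. The vertex sets of these intervals are pieces.

Each such piece $Q$ spans a subtree of $T$, so its diameter is at most $2D$. The set $Q^\circ$ is covered by three poor sets: the interval just before it closed, the closing vertex if that vertex is poor, and the leftover. Hence $\mathrm{val}(Q^\circ)<3\tau$. Each fallible vertex lies in at most $2\le\alpha$ pieces.

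In addition, make every rich vertex a singleton piece, which is its home. Every poor $u\in S\cap R$ takes one interval containing it as its home. Properties 1 and 2 hold.

For property 3, a rich end of $P$ is docked because it is reliable. A poor end lies in $Q^\circ$ for its home piece $Q$, so $Q$ is intact and that end is docked too. ∎

## 5. One trial

A *trial* on $(H,R,X,h)$ is the following random construction.

1. Apply Lemma 4 to $H[R]$ with $r=h$. Call the resulting trees *base trees*.
2. Set $A_0=X$. While $A_i\ne\emptyset$, apply Lemma 5 to $A_i$ to obtain *level-$i$ trees* $\mathcal T_i$ and the next terminal set $A_{i+1}$. The sizes halve, so there are at most $L$ levels.
3. For each $i$ and each $T\in\mathcal T_i$, build the cells of Lemma 8 with respect to $A_i$. Sample $K(Q)$ for each cell $Q$, using fresh randomness.

Loads in a level-$i$ tree refer to $A_i$. Give all trees and cells distinct names, and record the following data.

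* The **port** of $u\in R$ contains the names of the base trees containing $u$. For each level tree containing $u$, it also contains the name of the tree and the names, types and lists of the home cells of $u$ in that tree.
* The **status** of $z\in X$ contains the names of the cells containing $z$, and the pairs $(\text{name of }T,\ \mathrm{load}_T(z))$ with positive load.
* The **guards** of $z\in X$ form the set $K(z)=\bigcup_{Q\ni z}K(Q)\subseteq X$, where the union is over cells.

By Lemmas 5 and 8, their sizes in words are
$$|\text{port}|=O(L\alpha^2(b+1)),\qquad|\text{status}|=O(L\alpha^2),\qquad|K(z)|=O(L\alpha^2\tau). \tag{3}$$

Given a failure set $F$, the **hubs** of $u\in R$ are:

* the base trees containing $u$;
* the intact home cells of $u$;
* the usable level trees in which $u$ is docked.

The statuses of $F$ determine which cells are intact and which trees are usable. Once these statuses are loaded into dictionaries, the hubs of $u$ are found by one scan of its port.

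**Proposition 9.** Let $F$ be a failure set and let $u,v\in R$.

* (a) For every outcome of the trial, if $u$ and $v$ share a hub then $\mathrm{dist}_{H-F}(u,v)\le46\kappa h$.
* (b) Let $F$ and a short $u$–$v$ path $P$ in $H-F$ be fixed before the trial. With probability at least $1/2$, either $u$ and $v$ share a hub, or $P$ meets $K(z)$ for some $z\in F$.

*Proof.* (a) A common base tree or a common intact cell gives distance at most $2D$.

Suppose $u$ is docked in a usable tree. Then $u$ reaches an intact piece within distance $2D+h$, and reaches every vertex of that piece within a further $2D$. By Lemma 6, $u$ is within distance $5D+3h$ of the root in $H-F$. If the same holds for $v$, their distance is at most $10D+6h\le46\kappa h$.

(b) If $P$ avoids $X$, its vertices lie in a base tree, which is a common hub. So assume that $P$ meets $A_0=X$.

Consider two bad events at each level $i$:

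* $P$ misses $A_{i+1}$, and no tree of $\mathcal T_i$ contains all vertices of $P$;
* $\sum_{z\in F}\sum_{T\in\mathcal T_i}\mathrm{load}_T(z)\ge10Lf\lambda$.

Conditioned on the earlier levels, each has probability at most $1/(10L)$. The first bound is Lemma 5(c). The second follows from Lemma 5(b) and Markov's inequality. So with probability at least $4/5$ no bad event occurs. Fix such an outcome of step 2.

Every level tree is now usable. Let $i$ be the last index for which $P$ meets $A_i$. Then $P$ misses $A_{i+1}$, so $P$ is a path of $H[V(T)]$ for some $T\in\mathcal T_i$. The cells of $T$ are determined, and their guards have not yet been sampled.

Suppose some cell $Q$ of $T$ contains a vertex $z\in F$ and has $Q^\circ$ meeting $P$. By Lemma 7, $P$ meets $K(Q)\subseteq K(z)$ with probability at least $9/10$.

If there is no such cell, property 3 of Lemma 8 applies. Then either a common home cell or $T$ itself is a common hub.

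The overall probability is at least $\frac45\cdot\frac9{10}>\frac12$. ∎

We say that a trial *succeeds for $(P,F)$* if the conclusion of (b) holds.

## 6. The labeling schemes: proof of Theorem 1

We may assume $k\le\lceil\log_2n\rceil$ and $f\le n^2$. We use the $O(\log n)$ scales $h=1,2,4,\dots$, up to the first power of two that is at least the total edge length. The *scale of a path* $P$ with at least one edge is the scale with $\ell(P)\le h<2\ell(P)$.

In both schemes, $\kappa=O(k)$ is chosen so that
$$\alpha^5=\tilde O(n^{1/k}),\qquad \tau=\tilde O(f\alpha).$$
Names from different trials are distinct. Every label also stores the global parameters, and each port and status is tagged with its trial and scale. All constructions run in polynomial time.

### 6.1 Edge failures

Let $H$ be the subdivision of $G$, in which each half of an edge $e$ has length $\ell(e)/2$. Let $R=V(G)$, and identify $X$ with $E(G)$. Then $N\le n^2$ and $b=0$. Take $\kappa=10k$.

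Run $\Theta(\log n)$ independent trials at each scale. Let $\Pi(u)$ consist of the name of $u$ and all its ports. Let $K^*(e)$ be the union of the sets $K(e)$ over all trials, and let $K^*(F)=\bigcup_{e\in F}K^*(e)$.

**Labels.** The label of a vertex $u$ is $\Pi(u)$. The label of an edge $e$ contains its name and all its statuses. For each edge $xy\in K^*(e)$, it also contains the name and length of $xy$, together with $\Pi(x)$ and $\Pi(y)$.

By (3), $\Pi(u)$ has $\tilde O(\alpha^2)$ bits and $|K^*(e)|=\tilde O(f\alpha^3)$. So an edge label has $\tilde O(f\alpha^5)=\tilde O(fn^{1/k})$ bits.

**Decoding.** Call $s$, $t$ and the endpoints of the edges of $K^*(F)$ *known*. The query labels contain $\Pi(u)$ for every known $u$. Build an auxiliary graph on the known vertices as follows.

* Add the edges of $K^*(F)\setminus F$ with their lengths.
* For each trial, add one node for each hub of a known vertex. If the trial has scale $h$, join each known vertex to its hubs by edges of length $23\kappa h$.

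Return the $s$–$t$ distance in this graph. The running time is near-linear in the total size of the labels read.

**Lower bound on the answer.** Every original edge in the auxiliary graph belongs to $G-F$. Passing through a hub node costs $46\kappa h$. By Proposition 9(a), this is at least the distance in $G-F$ between the two vertices involved. So the answer is never too small.

**Upper bound on the answer.** Assume that $s\neq t$ are connected in $G-F$. Fix a shortest $s$–$t$ path $P^*$ in $G-F$, independently of the random choices. It has fewer than $n^2$ subpaths with at least one edge. By Proposition 9(b) and a union bound, with high probability each such subpath $P$ has a trial at its own scale that succeeds for $(P,F)$.

Delete the edges of $K^*(F)$ from $P^*$. These deleted edges are present in the auxiliary graph. Each remaining maximal subpath $P$ with at least one edge has known ends and contains no guard of $F$. So its ends share a hub in its successful trial, which joins them at cost $46\kappa h<92\kappa\,\ell(P)$.

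Summing along $P^*$, the answer is at most $92\kappa\,\ell(P^*)$. This proves Theorem 1(a).

### 6.2 Vertex failures

Now the known vertices may themselves be guards. We arrange that, in some trial, the two ends of a segment are reliable and therefore cannot be guards of that trial.

Let $H=G$, $\kappa=5k$ and $b=f+1$, and use the general construction of Lemma 8. Run $\Theta(f^2\log n)$ independent trials at each scale. In each trial, first put each vertex in $R$ independently with probability $q=1/(f+1)$, and let $X$ contain the rest. A trial is *valid for $F$* if $F\subseteq X$.

By a Chernoff bound, with high probability every vertex is reliable in only $O(f\log n)$ trials of each scale. If this fails, discard all trials. This makes the size bounds unconditional and adds only an inverse polynomial to the error probability.

Let $\Pi(u)$ consist of the name of $u$ and its ports in the trials where it is reliable. Let $K^*(z)$ be the union of the sets $K(z)$ over the trials where $z$ is fallible, and let $K^*(F)=\bigcup_{z\in F}K^*(z)$.

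**Labels.** The label of $z$ contains:

* $\Pi(z)$;
* for each trial, whether $z$ is fallible, and if so its status;
* $\Pi(g)$ for every $g\in K^*(z)$.

By (3), $\Pi(u)$ has $\tilde O(f^2\alpha^2)$ bits and $|K^*(z)|=\tilde O(f^3\alpha^3)$. So a label has $\tilde O(f^5n^{1/k})$ bits.

**Decoding.** The known vertices are $s$, $t$ and the vertices of $K^*(F)\setminus F$. The labels of $F$ identify the valid trials. For each valid trial, of scale $h$, join every known vertex that is reliable in that trial to its hubs by edges of length $23\kappa h$. Return the $s$–$t$ distance in the resulting graph.

The running time is again near-linear in the labels read. By Proposition 9(a), the answer is never too small.

**Upper bound on the answer.** Fix a shortest $s$–$t$ path $P^*$ in $G-F$, and a subpath $P$ with ends $u\ne v$. A trial is valid and has $u,v\in R$ with probability at least
$$q^2(1-q)^f\ge q^2/e.$$
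Conditioned on any such choice of $R$, a trial at the scale of $P$ succeeds for $(P,F)$ with probability at least $1/2$. So with high probability, every such subpath has a trial at its scale that is valid, makes both its ends reliable, and succeeds.

Cut $P^*$ at its known vertices. Let $P$ be a resulting segment, with ends $u,v$, and consider such a trial for $P$. A guard of $F$ in this trial lies in $X$, so it is neither $u$ nor $v$. It is not an interior vertex of $P$ either, because interior vertices are neither failed nor known.

Thus $P$ contains no guard of $F$ from this trial, and so $u$ and $v$ share a hub. They are joined at cost less than $92\kappa\,\ell(P)$. Summing over the segments proves Theorem 1(b). ∎

## 7. Oracles and the guarantee for all queries

**Proof of Theorem 2.** Store the following in dictionaries:

* $\Pi(u)$, once for each vertex $u$;
* all nonempty statuses;
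* the set $K(Q)$, once for each cell $Q$.

For edge failures, store each guard edge with its endpoints and length. For vertex failures, also store the set $R$ of each trial. A status names the cells containing its owner, so each label can be reassembled in time near-linear in its size bound. The query times and guarantees are therefore those of Theorem 1. It remains to bound the space.

*Edge failures.* Consider a level tree $T$ with $n_T$ reliable vertices. A subdivision vertex that has positive load in $T$, or lies in a cell of $T$, has a child in $T$. That child is reliable, so there are at most $n_T$ such subdivision vertices. Each has $O(1)$ status entries for $T$.

The tree has $O(n_T)$ cells, each with $O(\tau)$ guards. Within one trial, $\sum_Tn_T\le L\alpha n$. Adding the ports and summing over the $\tilde O(1)$ trials, the space is
$$\tilde O(\alpha\tau n+\alpha^2n)\le\tilde O(fn^{1+1/k}).$$

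*Vertex failures.* The ports, statuses and sets $R$ take $\tilde O(f^2\alpha^2n)$ space. By subadditivity, every cell satisfies
$$\mathrm{val}(Q^\circ)\le|Q\cap X|+\tau|Q\cap R|.$$
Each vertex lies in at most $L\alpha^2$ cells of a trial. So the guard sets of one trial have total size $O(L\alpha^2(n+\tau|R|))$.

There are $\tilde O(f^2)$ trials, and the sizes $|R|$ sum to $\tilde O(fn)$. The total space is therefore $\tilde O(f^2\alpha^3n)\le\tilde O(f^2n^{1+1/k})$. ∎

**Proof of Corollary 3.** There are at most $n^2(n^2+1)^f\le n^{3f+2}$ queries. Take $3f+2+\lceil c\rceil$ independent copies of the structure, each failing on a fixed query with probability at most $1/n$, and return the minimum answer. No copy underestimates. By a union bound, the probability that some query is overestimated beyond the stretch bound by every copy is at most $n^{-c}$. ∎
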